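\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\SD}{SD}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
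\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RZ}{\mathcal N}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\EE}{\mathcal E}
\newcommand{\oo}{\mathcal O}
\newcommand{\VV}{\mathbb V}
\newcommand{\UU}{\mathbb U}
\newcommand{\KK}{\mathbf K}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\OC}{\mathcal O_{\mathbb C_p}}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}
\newcommand{\red}{\mathrm{red}}

\title{An arithmetic fundamental lemma of Bump--Friedberg type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
W. Zhang's arithmetic fundamental lemma (AFL) concerns unitary Rapoport--Zink spaces of signature $(1,n-1)$ and the Rankin--Selberg integral. We formulate an AFL for the spaces of signature $(2,n-2)$, with orbital integrals attached to the Bump--Friedberg integral for the exterior square $L$-function. We prove it for all $n$, over every $p$-adic field with $p$ odd. The proof is local. It rests on an extension of Gross's formula for quasi-canonical liftings to CM points of arbitrary dimension and conductor.
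\end{abstract}

\maketitle

\section{Introduction}

\subsection{Arithmetic fundamental lemmas}
In W. Zhang's approach to higher dimensional Gross--Zagier formulas \cite{Zh12}, the contribution of an inert prime is governed by the \emph{arithmetic fundamental lemma} (AFL). Its \emph{analytic side} is the derivative of an orbital integral, and its \emph{geometric side} is an intersection number on a Rapoport--Zink space. The minuscule case was treated by local methods in \cite{RTZ}, \cite{LZ17} and \cite{HLZ}. The general case is a theorem of W. Zhang \cite{Zh21}, extended to all $p$-adic fields with $p$ odd in \cite{MZ} and \cite{ZZ}. These three proofs are global. They pass through the \emph{semi-Lie} form of the AFL, due to Liu \cite{Liu}. There the orbital integral is built from the data $(\GL_n\times\GL_n,\GL_n,F^n)$ of the Rankin--Selberg integral, and the intersection takes place on a product of two spaces of signature $(1,n-1)$.

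In signature $(2,n-2)$ the cohomology of unitary Shimura varieties realizes exterior squares. The exterior square $L$-function occurs in the Bump--Friedberg integral \cite{BF}, whose data are
$$(\GL_n,\ \GL_a\times\GL_{n-a},\ F^a),\qquad a=\lceil n/2\rceil .$$
A unitary analogue of this integral was proposed by Chen--Gan \cite{CG}, and related non-arithmetic fundamental lemmas are proved in \cite{Le} and \cite{LXZ}. The goal of this paper is to formulate and prove the semi-Lie AFL for these data. To our knowledge the identity has not been stated before. Our results are local, and we do not claim a global height formula.

\subsection{The main results}\label{sec:main}
Let $p$ be odd and let $F/\mathbb Q_p$ be finite, with uniformizer $\varpi$ and residue field $\mathbb F_q$. Let $E/F$ be unramified quadratic. Write $\RZ_n$ for the unitary Rapoport--Zink space of signature $(1,n-1)$. For $n\ge2$ write $\RZ$ for the one of signature $(2,n-2)$. The space $\VV$ of special quasi-homomorphisms of $\RZ$ is a split Hermitian $E$-space of dimension $n$ (see \S\ref{sec:special}).

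Let $e\in\End_E(\VV)$ be a self-adjoint idempotent whose image is non-split, of dimension $a$, and put $b=n-a$. The locus $\RZ^e\subseteq\RZ$ where $e$ lifts is isomorphic to $\RZ_a\times\RZ_b$. A nonzero $u\in e\VV$ defines the special divisor $\ZZ^e(u)=\ZZ(u)\times\RZ_b$ on it. Let $f$ be a second self-adjoint idempotent with non-split image. For instance, if $f=geg^{-1}$ with $g\in\mathrm U(\VV)$, then $\RZ^f=g\RZ^e$. We call $(e,f,u)$ \emph{regular semisimple} if the vectors
\begin{equation}\label{eq:words}
u,\quad fu,\quad efu,\quad fefu,\quad\ldots
\end{equation}
span $\VV$. In that case $\ZZ^e(u)\cap\RZ^f$ is a proper scheme, and the geometric side is
$$\Int(e,f,u):=\chi\big(\RZ,\ \oo_{\ZZ^e(u)}\otimes^{\mathbb L}\oo_{\RZ^f}\big).$$

The $F$-span $\VV_F$ of the vectors \eqref{eq:words} is an $F$-form of $\VV$ (see \S\ref{sec:triples}). Let $L$ be their $\oo_F$-span. We single out an idempotent $\varepsilon$. If $n$ is odd, then $a=(n+1)/2$, and $\varepsilon$ is whichever of $f$ and $1-f$ has rank $a$. If $n$ is even, then either $a=n/2$ and $\varepsilon=1-e$, or $a=n/2+1$ and $\varepsilon=e$. (The last case is needed for the induction.) Put
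\begin{equation}\label{eq:orb}
\Orb(e,f,u;s):=\sum_{L\subseteq L'\subseteq L^\vee}(-q^{-s})^{\operatorname{length}(\varepsilon L'/\varepsilon L)},
\end{equation}
where $L'$ runs over the $\oo_F$-lattices in $\VV_F$ that are stable under $e$ and $f$. Up to a transfer factor, this is the orbital integral of $\one_{\GL_n(\oo_F)}\otimes\one_{\oo_F^a\times\oo_F^a}$ for the action of the centralizers of $e$ and $f$ on $\GL_n(F)\times F^a\times F^a$, twisted by an unramified character of the block $\GL(\varepsilon\VV_F)$.

\begin{thmA}
Let $n\ge2$ and let $(e,f,u)$ be regular semisimple. Then $\Orb(e,f,u;0)=0$ and
$$\frac{d}{ds}\Big|_{s=0}\Orb(e,f,u;s)=\Int(e,f,u)\cdot\log q .$$
\end{thmA}

We prove this in Theorem \ref{thm:A}. The companion fundamental lemma is Theorem \ref{thm:FL}. To see the relation with the usual AFL, put $c=(e-f)^2$ and suppose that all eigenvalues of $c(1-c)$ are units. Then $\RZ^e\cap\RZ^f$ is the locus in $\RZ_{n/2}$ where $c$ lifts, and \eqref{eq:orb} is a Jacquet--Rallis orbital integral. Thus the two sides of Theorem A are new where $c(1-c)$ degenerates modulo $\varpi$.

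The main ingredient is a formula for the intersection of a special divisor with a CM point. Let $K/F$ be finite with $K'=E\otimes_FK$ a field. Let $\pi$ be a uniformizer of $K$ and $q_K$ the size of its residue field. Let $z$ be a point of $\RZ_n$ in characteristic $0$ whose $p$-divisible group $X$ is isogenous to the product of a group with complex multiplication by $K'$ and a group of signature $(0,*)$ (Definition \ref{def:CM}). Then the space of special quasi-homomorphisms of $\RZ_n$ has the form $\UU\oplus V'$, and the Tate module $T$ of $X$ is a self-dual lattice in $U\oplus V'$. Here $\UU$ and $U$ are the two Hermitian lines for $K'/K$. Let $\ord$ denote the valuation of the Hermitian norm on these lines (\S\ref{sec:lines}). Let $m_z(u)$ be the valuation at $z$ of a local equation of $\ZZ(u)$, normalized by $\val(\varpi)=1$.

\begin{thmB}
For $0\ne u_0\in\UU$ and $u'\in V'$ we have
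$$m_z(u_0+u')=\frac{\val(\pi)}{1+q_K^{-1}}\sum_{0\le i\le\ord(u_0)}q_K^{\,i}\cdot\vol\{v\in U:\ \ord(v)\ge i,\ v+u'\in T\}.$$
\end{thmB}

We prove this in Theorem \ref{thm:B}. There is no restriction on $T$ or on the ramification of $K$. For $K=F$ and $n\le2$, formulas of this kind come from Gross's quasi-canonical liftings (\cite{Gr}, \cite[\S8]{KR}). The case of maximal CM orders is treated by Howard \cite{Ho}.

\subsection{Novelty of the proof}

\subsubsection{Theorem A}
We fix $e,f$ and view both sides as functions of $u$. They agree by induction when $(u,u)$ is a unit. By the uncertainty principle it is then enough to show that their difference is an eigenfunction of the Fourier transform. In general neither side is an eigenfunction, and the point is to compute the two defects. On the geometric side the defect comes from the horizontal components of $\RZ^e\cap\RZ^f$. These are CM points of unbounded conductor, and Theorem B expresses the defect as an integral transform of their Tate modules (Proposition \ref{prop:geom}). On the analytic side the defect is the same transform of the values at $s=0$ on nearby Hermitian spaces (Proposition \ref{prop:an}). The fundamental lemma matches the two. No known case of the AFL is used.

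\subsubsection{Theorem B}
The starting point is the description of special cycles by Grothendieck--Messing theory in Li--Zhu \cite[Theorem 3.1.3]{LZ17}. It shows that, to first order, the obstruction to lifting $u$ lies in a line. We integrate this line to a one-dimensional formal group of extensions, and we identify that group with a disc in a group isogenous to a Lubin--Tate group. The radius of the disc is then forced by a duality of lattices. As in \cite{LZ17}, no computation with windows is needed.

\subsubsection{}
Several ideas come from elsewhere. Induction through the uncertainty principle is due to Beuzart-Plessis \cite{BP} and Li--Zhang \cite{LZ22}, and we quote the local modularity of vertical curves from \cite{LZ22}. The compatibility of orbital integrals at $s=0$ with the Fourier transform is as in \cite{Zh14}. Local constancy of intersection numbers is studied in general by Mihatsch \cite{Mi}. The group of extensions is modelled on Serre--Tate theory. Integral formulas for CM intersections obtained at infinite level appear, for Lubin--Tate spaces, in the work of Q. Li \cite{Li}.

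\subsection{Structure of the paper}
In \S\ref{sec:2} we collect the background and set up the intersection problem. In \S\ref{sec:3} we study the lifting of special homomorphisms and prove Theorem B. In \S\ref{sec:4} we compute the Fourier transforms of the two sides and prove Theorem A.

\section{Unitary Rapoport--Zink spaces}\label{sec:2}

The facts in \S\S\ref{sec:RZ}--\ref{sec:vertex} can be found in \cite{RZ}, \cite{VW}, \cite{KR}, \cite[\S2]{LZ17} and \cite[\S2]{LZ22}.

\subsection{The moduli spaces}\label{sec:RZ}
Let $\breve F$ be the completed maximal unramified extension of $F$, with ring of integers $W$ and residue field $k$. Let $\Cp$ be its completed algebraic closure. Let $\phi_0,\phi_1$ be the two $F$-embeddings of $E$ in $\breve F$. We view $\breve F$ as an $E$-algebra via $\phi_0$. The letter $R$ always denotes the ring of integers of a finite extension of $\breve F$ in $\Cp$.

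Our $p$-divisible groups are strict $\oo_F$-modules. Duality, Dieudonn\'e theory and Grothendieck--Messing theory are taken relative to $\oo_F$. If $\oo_E$ acts on $X$, then the covariant de Rham module splits as $D_0X\oplus D_1X$ according to $\phi_0,\phi_1$. We write $\Fil_iX$ for the kernel of $D_iX\to\Lie_iX$. A \emph{unitary $p$-divisible group} of signature $(r,n-r)$ is such an $X$, of dimension $n$ and relative height $2n$, with a compatible principal polarization and with $\Lie_0X$ of rank $r$. Then $\Fil_1X$ is the annihilator of $\Fil_0X$.

Fix a supersingular such group $\mathbb X$ over $k$. It is unique up to a quasi-isogeny respecting all structures. The space $\RZ_{r,n-r}$ classifies unitary $p$-divisible groups with such a quasi-isogeny to $\mathbb X$ modulo $\varpi$, called the framing. It is formally smooth over $W$ of relative dimension $r(n-r)$. We put $\RZ_n=\RZ_{1,n-1}$ and $\RZ=\RZ_{2,n-2}$. Let $\bar Y$ be the universal group over $\RZ_{0,1}=\Spf W$.

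\subsection{Special homomorphisms and special cycles}\label{sec:special}
Put $\VV=\Hom_{\oo_E}(\bar Y_k,\mathbb X)[1/\varpi]$, with the Hermitian form $(x,y)=y^*x$. It has dimension $n$. It is \emph{split}, meaning that it contains a self-dual lattice, if and only if $r$ is even. The algebra of $E$-linear quasi-endomorphisms of $\mathbb X$ is $\End_E(\VV)$. For $S\subseteq\VV$ let $\ZZ(S)$ be the closed formal subscheme where all elements of $S$ lift to homomorphisms $\bar Y\to X$. On $\RZ_n$, the cycle $\ZZ(u)$ is a Cartier divisor for $u\neq0$ (\cite[Proposition 3.5]{KR}). If $S$ spans $\VV$, then $\ZZ(S)\subseteq\RZ_n$ is a proper scheme over some $W/\varpi^N$ (\cite[\S2.10]{LZ22}).

Let $X$ be an $R$-point. The framing identifies $D_0X\otimes\Cp$ with $\VV\otimes_E\Cp$. We call the resulting map $\VV\to\Lie_0X\otimes\Cp$ the \emph{period} of $X$. A quasi-homomorphism of special fibers lifts to a quasi-homomorphism over $R$ if and only if it preserves the rational Hodge filtrations.

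Fix a generator $t$ of the Tate module $T(\bar Y)$. It identifies $T(X)$ with $\Hom_{\oo_E}(T(\bar Y),T(X))$, which is a self-dual Hermitian lattice for the form $y^*x$. We put $V(X)=T(X)[1/\varpi]$.

\subsection{Vertex lattices}\label{sec:vertex}
Let $r=1$. A \emph{vertex lattice} is a lattice $\Lambda\subseteq\VV$ with $\varpi\Lambda\subseteq\Lambda^\vee\subseteq\Lambda$. We have $\Lambda\ne\Lambda^\vee$ because $\VV$ is non-split. Write $\Lambda_W=\Lambda\otimes_{\oo_E}W$.

Let $M=M_0\oplus M_1$ be the Dieudonn\'e module of $x\in\RZ_n(k)$, with operators $\mathbf F$ and $\mathbf V$. Put $\Phi=\mathbf F\mathbf V^{-1}$. The Dieudonn\'e module of $\bar Y_k$ has a basis $1_0,1_1$ with $\mathbf F1_1=\mathbf V1_1=1_0$. Evaluation at $1_0$ identifies $\VV$ with $M_0[1/\varpi]^{\Phi}$. The smallest $\Phi$-stable lattice containing $M_0$ is $\Lambda(x)_W$ for a vertex lattice $\Lambda(x)$, and
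\begin{equation}\label{eq:vertex}
\Lambda(x)^\vee=\{u\in\VV:\ x\in\ZZ(u)\},\qquad \Lambda(x)^\vee_W\subseteq\mathbf VM_1
\end{equation}
(cf.\ \cite[Lemma 2.9.2, Corollary 3.1.4]{LZ17}). For each $\Lambda$, the points with $\Lambda(x)\subseteq\Lambda$ form a projective variety. These varieties form a locally finite cover of $\RZ_n^\red$.

\subsection{The Fourier transform}
Fix an unramified additive character $\psi$ of $F$. On a Hermitian space $V$ we use the self-dual measure and put $\wh\varphi(x)=\int_V\varphi(y)\psi(\tr_{E/F}(x,y))\,dy$. We extend this to distributions. We shall use the following result of Li--Zhang, who reduce it to Deligne--Lusztig curves and compute these directly.

\begin{thm}[{\cite[\S5.3, \S\S6.2--6.4]{LZ22}}]\label{thm:vertical}
Let $C\subseteq\RZ_n^\red$ be a projective curve. Then $u\mapsto\deg\oo(\ZZ(u))|_C$ extends to a Schwartz function $\Int_C$ on $\VV$, and $\wh{\Int}_C=-\Int_C$. \qed
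\end{thm}

\begin{lem}[Uncertainty principle]\label{lem:uncertainty}
Let $V\ne0$ and let $\varphi$ be a locally integrable function on $V$ with $\wh\varphi=\pm\varphi$. If $\varphi(u)=0$ whenever $(u,u)\notin\varpi\oo_F$, then $\varphi=0$ almost everywhere.
\end{lem}
\begin{proof}
Let $\SL_2(F)$ act on distributions by the Weil representation. The upper unipotent matrix with entry $y$ acts by $\psi(y(u,u))$, and the Weyl element acts by a multiple of the Fourier transform. So $\varphi$ is fixed by the upper and lower unipotent matrices with entry in $\varpi^{-1}\oo_F$. These generate $\SL_2(F)$. Hence $\psi(y(u,u))\varphi=\varphi$ for all $y\in F$, and $\varphi$ is supported on the null set $(u,u)=0$.
\end{proof}

\subsection{Hermitian lines}\label{sec:lines}
Let $K/F$ be finite, with uniformizer $\pi$, normalized valuation $\val_K$ and residue field of size $q_K$. Fix a generator $\delta$ of its different and put $K'=E\otimes_FK$. A \emph{Hermitian line} is a free $K'$-module $U$ of rank one with a non-degenerate Hermitian form $(\cdot,\cdot)_K$. We regard it as a Hermitian $E$-space via $\tr_{K'/E}(\delta^{-1}(\cdot,\cdot)_K)$. If $K'$ is not a field, there is one Hermitian line, and it is split.

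Suppose that $K'$ is a field. Put
$$\ord(v)=\val_K(v,v)_K,\qquad U(i)=\{v\in U:\ \ord(v)\ge i\}.$$
There are two lines, distinguished by the parity of $\ord$. The even line is split. The odd line is non-split, because the residue degree of $K/F$ is odd. We have $U(i)^\vee=U(-i-1)$. The volume of $U(i)$ is $q_K^{-i}$ if $i$ has the parity of $U$, and $q_K^{-i-1}$ otherwise.

Let $U$ and $\UU$ be the two lines, in either order, and let $V'$ be a Hermitian space. For a Schwartz function $\varphi$ on $U\oplus V'$ define functions on $\UU\oplus V'$ by
\begin{equation}\label{eq:P}
P_i\varphi(u_0,u')=\frac{q_K^{\,i}}{1+q_K^{-1}}\,\one_{\UU(i)}(u_0)\int_{U(i)}\varphi(v,u')\,dv,\qquad P\varphi=\sum_{i\in\mathbb Z}P_i\varphi .
\end{equation}
The sum converges in $L^1$ as $i\to\infty$, and uniformly as $i\to-\infty$. Since $\vol U(i)\cdot\vol\UU(i)=q_K^{-2i-1}$, Parseval's formula gives
\begin{equation}\label{eq:Phat}
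\wh{P_i\varphi}=P_{-i-1}\wh\varphi .
\end{equation}

\subsection{Regular semisimple triples}\label{sec:triples}
Let $V$ be any Hermitian space of dimension $n\geq1$. Let $e,f$ be self-adjoint idempotents and let $u\in eV$. Assume that $(e,f,u)$ is regular semisimple, that is, that the vectors \eqref{eq:words} span $V$. Their inner products have the form $((efe)^iu,u)$, so they lie in $F$. Hence these vectors span an $F$-form $V_F$ of $V$.

Let $V_i$ be the $E$-span of the first $i$ vectors. It is stable under $e$ for odd $i$, and under $f$ for even $i$. If $V_i=V_{i+1}$, then $V_i$ is stable under both and equals $V$. So $\dim V_i=i$ for $i\le n$. The relevant idempotent has rank $\lceil i/2\rceil$ on $V_i$. Applying this with $i=n-1,n$ gives the list of ranks in \S\ref{sec:main}. It also gives a uniform description of $\varepsilon$: \emph{it is the idempotent among $e,1-e$ (for $n$ even) or $f,1-f$ (for $n$ odd) that acts as the identity on $V/V_{n-1}$.}

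We define $\Orb(e,f,u;s)$ by \eqref{eq:orb}. The sum is over the finitely many lattices $L'\subseteq V_F$ that are stable under $e,f$ and satisfy $u\in L'\cap L'^\vee$. If there are any, $L$ is the smallest. Put
$$\partial\!\Orb(e,f,u)=(\log q)^{-1}\tfrac{d}{ds}\big|_{s=0}\Orb(e,f,u;s).$$
Let $\SD(e,f,u)$ be the number of self-dual $\oo_E$-lattices in $V$ that contain $u$ and are stable under $e,f$. None of these quantities changes when $f$ is replaced by $1-f$.

\subsection{The intersection problem}\label{sec:problem}
Return to $\RZ$, and assume that $e\VV$ and $f\VV$ are non-split. Over $\RZ^e$ we have $X=eX\times(1-e)X$. By \S\ref{sec:special}, $\Lie_0$ has odd rank on each factor, hence rank one. This gives $\RZ^e\cong\RZ_a\times_W\RZ_b$, which has dimension $n-1$ and codimension $n-2$. The same holds for $\RZ^f=\RZ^{1-f}$.

Let $L_E$ be the $\oo_E$-span of the first $n$ vectors \eqref{eq:words}. Then
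\begin{equation}\label{eq:proper}
\ZZ^e(u)\cap\RZ^f\subseteq\ZZ(eL_E)\times\ZZ((1-e)L_E)\subseteq\RZ_a\times\RZ_b .
\end{equation}
The middle term is a proper scheme over some $W/\varpi^N$. So $\Int(e,f,u)$ is well defined.

\section{Lifting special homomorphisms at CM points}\label{sec:3}

In this section we fix $z\in\RZ_n(R)$, with $p$-divisible group $X$ and Tate module $T$. We write $\VV$ for the non-split space attached to $\RZ_n$, and $\Lambda$ for the vertex lattice of the reduction of $z$.

\subsection{The group of extensions}

\begin{defn}
Let $S$ be an $R$-scheme on which $\varpi$ is locally nilpotent. Let $\EE(S)$ be the group, under Baer sum, of isomorphism classes of pairs $(X',s)$. Here
$$0\to X_S\to X'\to\bar Y_S\to0$$
is an $\oo_E$-linear extension of strict $\oo_F$-modules, and $s:\bar Y_S\to X'$ is an $\oo_E$-linear quasi-homomorphism splitting it.
\end{defn}

By rigidity, $u\in\VV$ gives a quasi-homomorphism $\bar Y\to X$ over each $R/\varpi^N$. We obtain a point
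$$[u]:=(X\times\bar Y,\ (u,1))\in\EE(R).$$
It vanishes modulo an ideal of $R$ exactly when $u$ lifts modulo that ideal.

\begin{lem}\label{lem:smooth}
The functor $\EE$ is a formal scheme, locally formally of finite type and formally smooth of relative dimension one over $R$.
\end{lem}
\begin{proof}
A pair $(X',s)$ gives a quasi-isogeny $X\times\bar Y\to X'$. So $\EE$ is a subfunctor of the Rapoport--Zink space over $R$ of $\oo_E$-linear quasi-isogenies of $X_k\times\bar Y_k$, without polarization. The condition that $X\to X'$ and $X'\to\bar Y$ are homomorphisms is closed (\cite[Proposition 2.9]{RZ}). Exactness is then an open condition, tested on the $\varpi$-torsion. This proves representability.

Consider a square-zero thickening with ideal $I$. By Grothendieck--Messing theory, a lift of $(X',s)$ is a lift of the Hodge filtration of $X'$ compatible with those of $X$ and $\bar Y$. We must have $\Fil_1X'=\Fil_1X$. The choice of $\Fil_0X'$ is the choice of a complement to $\Lie_0X$ in the rank two module $D_0X'/\Fil_0X$. So lifts exist locally and form a torsor under $I\otimes\Hom(D_0\bar Y,\Lie_0X)$.
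\end{proof}

We write $\Spf R[[x]]$ for the completion of $\EE$ at the origin. By \eqref{eq:vertex}, $[u]$ lies in this completion if and only if $u\in\Lambda^\vee$. In that case $m_z(u)=\val x([u])$.

\begin{lem}\label{lem:connected}
The identity component $\EE^0$ contains $[u]$ for all $u\in\Lambda$. It is a quasi-compact smooth $\varpi$-adic formal scheme over $R$ with integral special fiber.
\end{lem}
\begin{proof}
Let $M$ be the Dieudonn\'e module of $X_k$. Put $\Omega_0=\Lambda/\Lambda^\vee$, $\Omega=\Omega_0\otimes k$ and $A=M_0/\Lambda_W^\vee\subseteq\Omega$. Consider the algebraic group
$$H=\{y\in\Omega:\ \Phi y-y\in A\}.$$
The map $\Phi-1:H\to A$ is a Galois cover with group $\Omega_0$. We claim that $H$ is connected. Otherwise $H^0\cap\Omega_0$ is a proper $\mathbb F_{q^2}$-subspace of $\Omega_0$, so it is killed by a nonzero linear form $\lambda$. The push-out of the cover along $\lambda$ is then trivial. It is given by $w^{q^2}-w=\lambda|_A$, so $\lambda|_A=0$. Thus $A$ lies in a proper $\Phi$-stable subspace of $\Omega$, which contradicts the minimality of $\Lambda$.

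For $y\in\Lambda_W$ with $\Phi y-y\in M_0$, the lattice
$$M+W(1_0+y)+W(1_1+\mathbf V^{-1}y)$$
is stable under $\mathbf F$ and $\mathbf V$. By \eqref{eq:vertex} it depends only on the image of $y$ in $H$. The same formula makes sense over any perfect $k$-algebra. By Dieudonn\'e theory over perfect rings it defines a morphism from the perfection of $H$ to $\EE$. This morphism sends $u\in\Omega_0$ to the reduction of $[-u]$, which proves the first assertion.

Since $\Lambda\ne\Lambda^\vee$, it follows that $\EE^\red$ has positive dimension at the origin. Its complete local ring there is a quotient of $k[[x]]$, so it equals $k[[x]]$. By translation, $\EE\otimes_Rk=\EE^\red$ is a smooth group scheme over $k$. Its identity component is quasi-compact and integral, and the second assertion follows.
\end{proof}

\subsection{Comparison with a one-dimensional $p$-divisible group}
For a $p$-divisible group $H$ over $\OC$, put $\tilde H=\varprojlim_{\varpi}H(\OC)$. Then $H(\OC)=\tilde H/T(H)$, and $\tilde H$ is functorial for quasi-homomorphisms modulo $\varpi$. We use three facts from \cite{SW}.
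\begin{enumerate}
\item (\cite[\S3.2]{SW}) The logarithm $\tilde H\to\Lie H\otimes\Cp$ lifts to a quasi-logarithm $\tilde H\to D(H)\otimes\Cp$, which has the same functoriality. The image of $T(H)$ spans the Hodge filtration.
\item (\cite[Theorem B, \S3.4]{SW}) The functor $H\mapsto(T(H),\Lie H\otimes\Cp)$ is an equivalence onto pairs consisting of a finite free $\mathbb Z_p$-module $T$ and a subspace of $T\otimes\Cp(-1)$. The logarithm makes the rigid generic fiber $H_\eta$ an \'etale torsor under $V(H)/T(H)$ over the vector group $\Lie H\otimes\Cp$.
\item (\cite[\S5.1]{SW}) We have $\tilde H=H^0(\mathcal F(H))$ for a vector bundle $\mathcal F(H)$ on the Fargues--Fontaine curve, again with the same functoriality. The map $V(H)\otimes_{\mathbb Q_p}\oo\to\mathcal F(H)$ is injective, with cokernel $\Lie H\otimes\Cp$ placed at $\infty$.
\end{enumerate}

Let $G\to X_{\OC}$ be the one-dimensional $p$-divisible group attached by (2) to $(T,\Lie_0X\otimes\Cp)$. It may have an \'etale part. By (2), $G_\eta$ is the closed subspace $\log^{-1}(\Lie_0X\otimes\Cp)$ of $X_\eta$. Its identity component $G^0_\eta$ is an open unit disc. We write $\val$ for the valuation of a coordinate on the formal group $G^0$.

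For a point $(X',s)$ of $\EE$ over an $\OC$-scheme, the image of $s(t)$ in $X'$ maps to zero in $\bar Y$, so it lies in $X$. This defines a homomorphism $\kappa:\EE_{\OC}\to X_{\OC}$. The point $\kappa([u])$ is the image of $u(t)\in\tilde X$.

\begin{lem}\label{lem:kappa}
On $\OC$-points, $\kappa$ is injective and takes values in $G(\OC)$.
\end{lem}
\begin{proof}
By (1), the quasi-logarithm of $t$ spans $\Fil_0\bar Y=D_0\bar Y$ rationally. So the quasi-logarithm of $s(t)$ lies in $D_0X'\otimes\Cp$. Hence $\log\kappa(X',s)$ lies in $\Lie_0X'\otimes\Cp=\Lie_0X\otimes\Cp$.

Suppose $\kappa(X',s)=0$. Then $s(t)\in T(X')$, so $s$ preserves the Hodge filtrations by (1). Hence some $\varpi^Ns$ lifts to a homomorphism over $\OC$. It maps $T(\bar Y)$ into $\varpi^NT(X')$, so it kills $\bar Y[\varpi^N]$. Thus $s$ is a homomorphism and $(X',s)=0$.
\end{proof}

Define $h(u)=\val\kappa([u])$ if $\kappa([u])\in G^0(\OC)$, and $h(u)=0$ otherwise.

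\begin{prop}\label{prop:radius}
There is a real number $r>0$ such that
$$m_z(u)=\max(h(u)-r,\,0)\quad\text{for all }u\in\VV,\qquad h(u)=r\quad\text{for all }u\in\Lambda\setminus\Lambda^\vee .$$
\end{prop}
\begin{proof}
By Lemma \ref{lem:connected}, the generic fiber of $\EE^0$ over $\Cp$ is smooth, connected and quasi-compact. By Lemma \ref{lem:kappa}, $\kappa$ maps it to the disc $G_\eta^0$, so we may view $\kappa$ as an analytic function on it. Write $\kappa=\alpha\kappa_0$, where $\alpha\in\Cp$ and $\kappa_0$ is a function on $\EE^0_{\OC}$ with nonzero reduction. Put $r=\val\alpha$. The maximum principle gives $r>0$.

Since the special fiber is integral, the expansion of $\kappa_0$ in $\OC[[x]]$ also has nonzero reduction. By injectivity its only zero in the open unit disc is $x=0$. This zero is simple, because $\kappa$ is a nonzero homomorphism in characteristic $0$. So $\kappa_0$ has Weierstrass degree one. Hence $\kappa$ maps the residue disc of the origin bijectively onto $\{\val>r\}$, and $\val\kappa=r+\val x$ on it. This proves the formula for $u\in\Lambda^\vee$.

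If $u\notin\Lambda^\vee$, then $m_z(u)=0$, and injectivity gives $h(u)\le r$. If $u\in\Lambda$, then $[u]\in\EE^0$ by Lemma \ref{lem:connected}, so $h(u)\ge r$.
\end{proof}

\subsection{Proof of the lifting formula}\label{sec:CM}

\begin{defn}\label{def:CM}
Let $K$ be as in \S\ref{sec:lines}, with $K'$ a field. We call $z$ a \emph{CM point} for $K$ if there is an orthogonal decomposition $\VV=\UU\oplus V'$, with $\UU$ a Hermitian line, such that the period of $X$ kills $V'$ and is $\tau$-linear on $\UU$ for an embedding $\tau:K'\to\Cp$ extending $\phi_0$.
\end{defn}

Assume this from now on. The algebra $K'\times\End_E(V')$ preserves $\Fil_0X$. It is stable under adjoints, so it preserves $\Fil_1X$ as well. Therefore $X$ is isogenous to $X_0\times(\bar Y\otimes V')$, where $X_0$ has complex multiplication by $K'$. Let $\Psi$ be the formal sum of the embeddings of $K'$ extending $\phi_1$. The CM type of $X_0$ is $\Psi-\bar\tau+\tau$, where $\bar\tau$ is the conjugate of $\tau$ over $K$. We have $V(X)=U\oplus V'$, where $U=V(X_0)$ is a Hermitian line.

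\emph{The lines $U$ and $\UU$ have opposite parity.} To see this, multiply the quasi-polarization of $X_0$ by an element of $K^\times$ so that $U$ becomes even. This rescales the two forms in the same way. A self-dual lattice in $U$ then gives a unitary $p$-divisible group of signature $(1,*)$. So $\UU$ has become non-split, that is, odd.

The group $G^0$ has Tate module $T\cap U$ and CM type $\tau$, and $\tilde G=\tilde G^0\oplus V'$. For $N$ of the parity of $U$, let $G_N$ be the group isogenous to $G^0$ with Tate module $U(N)$. By (2) it is the Lubin--Tate group of $(K',\tau)$. We choose on it a coordinate with $[\pi](x)=\pi x+x^{Q}$, where $Q=q_K^2$. For $y=(y_0,y_1,\ldots)\in\varprojlim_\pi G_N(\OC)=\tilde G^0$ put
$$\nu_N(y)=\lim_{i\to\infty}Q^i\val(y_i).$$
Then $\nu_N(\pi y)=Q\nu_N(y)$ and $\nu_N(y+y')\ge\min(\nu_N(y),\nu_N(y'))$, and $\nu_N$ is invariant under $\oo_{K'}^\times$. The Newton polygon of $[\pi]$ shows that $\nu_N$ takes the value $\rho:=\val(\pi)/(1-Q^{-1})$ on generators of $U(N)$, and that
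\begin{equation}\label{eq:nu}
\val(y_0)=\nu_N(y)\qquad\text{if }\nu_N(y)<\rho .
\end{equation}
The function $\nu=\rho^{-1}q_K^N\nu_N$ is independent of $N$, and $\nu(v)=q_K^{\ord(v)}$ for $v\in U$. By Lemma \ref{lem:kappa}, the map $u_0\mapsto u_0(t)$ sends $\UU$ to $\tilde G^0$. It is $K'$-linear. We write $\nu(u_0)$ for $\nu(u_0(t))$.

\begin{lem}\label{lem:shift}
There is an integer $\mu$, depending only on the quasi-polarized group $X_0$ up to isogeny, such that $\nu(u_0)=q_K^{\ord(u_0)+2\mu}$ for all nonzero $u_0\in\UU$.
\end{lem}
\begin{proof}
If $H$ has complex multiplication by $K'$, then $\mathcal F(H)$ is a line bundle on the Fargues--Fontaine curve for $K'$. The points of this curve above $\infty$ are indexed by the embeddings of $K'$. By (3), the divisor of a nonzero element of $V(H)$ is the CM type of $H$.

The vector $u_0$ extends to a $K'$-linear quasi-isogeny $\bar Y\otimes_{\oo_E}\oo_{K'}\to X_0$ modulo $\varpi$. So the section $u_0(t)$ of $\mathcal F(X_0)$ has divisor $\Psi$. A nonzero $v\in U$ has divisor $\Psi-\bar\tau+\tau$ in $\mathcal F(X_0)$, and divisor $\tau$ in the subsheaf $\mathcal F(G^0)$. Hence $u_0(t)$ has divisor $\bar\tau$ in $\mathcal F(G^0)$.

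The group law of $G_N$ is defined over $\oo_K$. So $\Pi:x\mapsto x^{q_K}$ is an isogeny of $G_N$ modulo $\pi$. It is $K'$-linear if the source is given the conjugate action, for which the CM type is $\bar\tau$. Thus $\Pi v$ also has divisor $\bar\tau$, and so $u_0(t)\in K'^\times\cdot\Pi v$. Since $\nu(\Pi v)=q_K\nu(v)$, the ratio $\nu(u_0)/\nu(v)$ is an odd power of $q_K$. The lemma follows, because $U$ and $\UU$ have opposite parity.
\end{proof}

For $i\in\mathbb Z$ define
$$T'(i)=V'\cap(T+U(i)),\qquad H_i=\UU(i-2\mu)\oplus T'(i),\qquad w_i=\frac{\val(\pi)}{1+q_K^{-1}}\,q_K^{\,i}\vol(T\cap U(i)).$$
The $H_i$ form a decreasing chain of lattices in $\VV$. As $T$ is self-dual, $T'(i)^\vee$ is the projection to $V'$ of $T\cap(U(-i-1)\oplus V')$. That is, $T'(i)^\vee=T'(-i-1)$.

\begin{lem}\label{lem:h}
For $u=u_0+u'$ with $u_0\ne0$ we have $h(u)=\sum_{i\in\mathbb Z}w_i\one_{H_i}(u)$.
\end{lem}
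\begin{proof}
Let $S=\{v\in U:\ v+u'\in T\}$. If $S$ is empty, then $\kappa([u])\notin G^0(\OC)$ and both sides vanish. Otherwise $S$ is a coset of $T\cap U$, and $\kappa([u])$ is the image of $u_0(t)-v\in\tilde G^0$ for any $v\in S$. By Lemma \ref{lem:shift} we have $\nu(u_0)\ne\nu(v)$, so
$$\nu(u_0(t)-v)=\min(\nu(u_0),\nu(v)).$$
Take $N$ large. The isogeny $G_N\to G^0$ has kernel $(T\cap U)/U(N)$. By Weierstrass preparation, the valuation of a point of $G^0$ is the sum of the valuations of its preimages. Formula \eqref{eq:nu} applies to each preimage of $\kappa([u])$. Therefore
$$h(u)=\sum_{v\in S/U(N)}\nu_N(u_0(t)-v)=\rho\int_S q_K^{\min(\ord(u_0)+2\mu,\ \ord(v))}\,dv .$$
Now substitute $q_K^{\,l}=(1-q_K^{-1})\sum_{i\le l}q_K^{\,i}$. The volume of $S\cap U(i)$ is $\vol(T\cap U(i))$ if $u'\in T'(i)$, and zero otherwise. This gives the formula.
\end{proof}

\begin{thm}\label{thm:B}
On the set $u_0\neq0$ we have $m_z=\val(\pi)\sum_{i\ge0}P_i\one_T$. In other words, Theorem B holds.
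\end{thm}
\begin{proof}
The number $r$ of Proposition \ref{prop:radius} is a positive value of $h$ at a vector with $u_0\ne0$. By Lemma \ref{lem:h}, $r=\sum_{l<i}w_l$ for some $i$. On the dense set $u_0\ne0$ we then have
$$m_z=\sum_{l\ge i}w_l\one_{H_l},\qquad\{h>r\}=H_i,\qquad\{h\ge r\}=H_{i-1}.$$
Proposition \ref{prop:radius} gives $H_i=\Lambda^\vee$ and $\Lambda\subseteq H_{i-1}$. Thus
\begin{equation}\label{eq:chain}
H_i\subsetneq H_i^\vee\subseteq H_{i-1}.
\end{equation}
It remains to show that $\mu=0$ and $i=0$.

To compute $\mu$ we may change $V'$ and $T$ while keeping $X_0$. Take for $V'$ a copy of $U$ with the negative form. For $N\ge2$ of the parity of $U$, take
$$T=\{(v,v')\in U(-N)\oplus U(-N):\ v-v'\in U(N)\}.$$
This lattice is self-dual, so it defines a CM point after enlarging $R$. We have $T'(l)=U(l)$ for $|l|\le N$. Hence each of the chains $B(l)=\UU(l)$ and $B(l)=T'(l)$ satisfies $B(l)^\vee=B(-l-1)$ and $B(0)\ne B(-2)$. For such a chain, $B(l)\subseteq B(l)^\vee$ forces $l\ge-1$, and $B(l)^\vee\subseteq B(l-1)$ forces $l\le0$. By \eqref{eq:chain}, both $i-2\mu$ and $i$ lie in $\{-1,0\}$. So $\mu=0$.

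Return to the given $T$. Now $H_l^\vee=H_{-l-1}$ for all $l$, and the strict inclusion in \eqref{eq:chain} gives $i\ge0$. Suppose $i\ge1$. Then $H_{i-1}\subseteq H_{-i}\subseteq H_{-i-1}\subseteq H_{i-1}$, so $H_{-i}=H_{-i-1}$. Taking duals gives $H_{i-1}=H_i$, which contradicts \eqref{eq:chain}. Hence $i=0$.
\end{proof}

\begin{cor}\label{cor:horizontal}
We have $m_z+\wh{m}_z=\val(\pi)\,P\one_T$.
\end{cor}
\begin{proof}
Combine Theorem \ref{thm:B} with \eqref{eq:Phat} and $\wh\one_T=\one_T$.
\end{proof}

\begin{rem}
Take $K=F$. For $n=1$ the theorem gives Gross's length $(\ord(u)+1)/2$. Let $n=2$ and $T\cap U=U(l)$ with $l\ge1$, so that $z$ is a quasi-canonical lifting of degree $q^l+q^{l-1}$. For $u\in\UU$ with $0\le\ord(u)<l$ the theorem gives the length $1+q+\cdots+q^{\ord(u)}$, in agreement with \cite[\S8]{KR}.
\end{rem}

\section{The intersection formula}\label{sec:4}

Statements about $\Orb$ and $\SD$ below refer to an arbitrary Hermitian space $V$. Statements about $\Int$ refer to the situation of \S\ref{sec:problem}.

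\subsection{Cancellation of a unit vector}

\begin{prop}\label{prop:cancel}
Let $(e,f,u)$ be regular semisimple, with $n\ge2$ and $(u,u)\notin\varpi\oo_F$. Then either $\Orb$, $\SD$ and $\Int$ all vanish, or they equal the same quantities for a regular semisimple triple in dimension $n-1$.
\end{prop}
\begin{proof}
All three vanish unless $(u,u)$ and $(fu,u)$ are integral. So assume that $(u,u)$ is a unit and that $\alpha=(fu,u)/(u,u)$ lies in $\oo_F$. Replacing $f$ by $1-f$ if necessary, we may assume that $\alpha$ is a unit. Then $w=fu$ has unit norm. Let $\mathrm{pr}_w$ be the orthogonal projection onto $Ew$. The self-adjoint idempotent $f-\mathrm{pr}_w$ kills $u$. On $V^\flat=u^\perp$ define
$$e^\flat=1-(f-\mathrm{pr}_w),\qquad f^\flat=e,\qquad u^\flat=w-\alpha u .$$
Then $e^\flat u^\flat=u^\flat$. As $\mathrm{pr}_w$ has image in $V_2$, induction on $i$ gives $V_i=Eu\oplus V^\flat_{i-1}$. So the new triple is regular semisimple.

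A lattice $L'$ with $u\in L'\cap L'^\vee$ splits as $\oo_Fu\oplus L'^\flat$. It is stable under $e$ if and only if $L'^\flat$ is stable under $f^\flat$. If it is stable under $f$, then $w\in L'\cap L'^\vee$. Whenever $w\in L'\cap L'^\vee$, the map $\mathrm{pr}_w$ preserves $L'$. Hence $L'$ is stable under $f$ if and only if $L'^\flat$ is stable under $e^\flat$ and $u^\flat\in L'^\flat\cap(L'^\flat)^\vee$. This matches the index sets in \eqref{eq:orb}. The same argument over $\oo_E$ proves the claim for $\SD$.

The map $\mathrm{pr}_w$ is zero on $L'/L=L'^\flat/L^\flat$. So $e$ and $f$ act there as $f^\flat$ and $1-e^\flat$. By the description in \S\ref{sec:triples}, $\varepsilon$ acts as $\varepsilon^\flat$. This proves the claim for $\Orb$.

Finally consider $\Int$. The non-split space $f\VV$ contains a vector of unit norm and has nonzero complement, so $n\ge3$. The images of $e^\flat$ and $f^\flat$ are non-split. Over $\ZZ(u)\subseteq\RZ$ the homomorphism $u$ splits off a factor $\bar Y$. Hence $\ZZ(u)$ is the space $\RZ^\flat=\RZ_{2,n-3}$, of codimension two. The argument given for lattices applies to $p$-divisible groups, and gives equalities of formal subschemes of $\RZ^\flat$:
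$$\ZZ^e(u)=(\RZ^\flat)^{f^\flat},\qquad\RZ^\flat\cap\RZ^f=\ZZ^{e^\flat}(u^\flat).$$
The second has codimension two in the regular formal scheme $\RZ^f$. So $\RZ^\flat$ and $\RZ^f$ are Tor-independent, and
$$\oo_{\ZZ^e(u)}\otimes^{\mathbb L}_{\oo_\RZ}\oo_{\RZ^f}=\oo_{(\RZ^\flat)^{f^\flat}}\otimes^{\mathbb L}_{\oo_{\RZ^\flat}}\oo_{\ZZ^{e^\flat}(u^\flat)} .$$
Taking Euler characteristics finishes the proof.
\end{proof}

\subsection{Reduction to generic pairs}\label{sec:generic}
We write $G_0$ for the Grothendieck group of coherent sheaves. Its subgroup $F_d$ is generated by the sheaves with support of dimension at most $d$.

\begin{lem}\label{lem:cone}
Let $A,B$ be closed formal subschemes of a regular formal scheme, locally formally of finite type over $W$. Assume that $B$ is regular, with normal bundle $\mathfrak N$ of rank $d$, and that $Z=A\cap B$ is a noetherian scheme. Let $\mathfrak C\subseteq\mathfrak N|_Z$ be the normal cone of $Z$ in $A$. Then the pull-back isomorphism $G_0(Z)\cong G_0(\mathfrak N|_Z)$ sends $\sum(-1)^i[\Tor_i(\oo_A,\oo_B)]$ to $[\oo_{\mathfrak C}]$. In particular the former class lies in $F_{\dim A-d}$.
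\end{lem}
\begin{proof}
The inverse of pull-back is derived restriction to the zero section, which is computed by the Koszul complex of $\oo_{\mathfrak C}$. Filtering by powers of the ideal of $B$ gives a spectral sequence from the homology of this complex to $\Tor_*(\oo_A,\oo_B)$. It converges by the Artin--Rees lemma, as in \cite[Chapter IV, A.3]{Se}. This proves the first claim. Pull-back to a vector bundle is surjective on Chow groups (\cite[Proposition 1.9]{Fu}). By induction on $l$ it therefore maps $F_l$ onto $F_{l+d}$. Since $\dim\mathfrak C\le\dim A$, the second claim follows.
\end{proof}

The self-adjoint element $c=(e-f)^2$ commutes with $e$ and $f$. We call $(e,f)$ \emph{generic} if the eigenvalues of $c$ on $(1-e)V$ are distinct and different from $0$ and $1$.

\begin{lem}\label{lem:constancy}
For $g\in\mathrm U(V)$ close to $1$, replacing $f$ by $gfg^{-1}$ changes none of $\Orb$, $\SD$ and $\Int$. One can choose such a $g$ with $(e,gfg^{-1})$ generic.
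\end{lem}
\begin{proof}
In the basis formed by the first $n$ vectors \eqref{eq:words}, the Gram matrix and the matrices of $e,f$ vary continuously. Stability of a lattice is an open and closed condition. This settles $\Orb$ and $\SD$.

For $\Int$, the lattice $L_E$ is locally constant, and hence so is the proper scheme $Y$ in the middle of \eqref{eq:proper}. If $g$ is close enough to $1$, then $g-1$ and $g^{-1}-1$ lift to endomorphisms over the first infinitesimal neighborhood of $Y$ in $\RZ$. So $g$ acts trivially on that neighborhood. Therefore $Z=\ZZ^e(u)\cap\RZ^f$ equals $\ZZ^e(u)\cap g\RZ^f$. Moreover $g$ identifies the normal bundles of $\RZ^f$ and $g\RZ^f$ along $Z$, compatibly with the embeddings of the normal cone of $Z$ in $\ZZ^e(u)$. Now apply Lemma \ref{lem:cone}.

Genericity is a Zariski open condition on $g$. It is non-empty for the ranks listed in \S\ref{sec:main}, as the description below shows. Every neighborhood of $1$ is Zariski dense, so the last claim follows.
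\end{proof}

From now on we fix a generic pair $(e,f)$ belonging to a regular semisimple triple. Over $\bar F$, each eigenvector of $c$ in $(1-e)V$ generates a simple two-dimensional module for $e,f$. The space $V$ is the sum of these $b$ modules and of $a-b\le2$ lines in $eV$, on which $c=1-f$. If there are two lines, $f$ has rank one on their sum. So $c$ has a different eigenvalue on each of the $a$ summands, and both $e$ and $\varepsilon$ have rank one on each. It follows that
$$\KK:=F[c]=\prod_jK_j$$
is \'etale of degree $a$, that $E\otimes\KK$ is the commutant of $e,f$, and that $eV=\bigoplus_jU_j$ is an orthogonal sum of Hermitian lines for the $K_j$. The triple $(e,f,u)$ is regular semisimple exactly when $\xi(u):=((u_j,u_j)_{K_j})_j$ lies in $\KK^\times$. We call such $u$ \emph{regular}, and we view $\Orb$, $\partial\!\Orb$, $\SD$ and $\Int$ as functions of $u$. From now on $\Orb$ denotes the value at $s=0$.

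Let $d_j$ be the residue degree of $K_j/F$. We call $j$ \emph{inert} if $K_j'$ is a field, that is, if $d_j$ is odd. For inert $j$, let $V^{(j)}$ be $V$ with the form on its $j$-th component multiplied by a uniformizer of $K_j$. The pair $(e,f)$ is generic on $V^{(j)}$, and we write $\Orb^{(j)}$ and $\SD^{(j)}$ for the resulting functions. Let $P^{(j)}$ be the operator \eqref{eq:P} in the $j$-th variable. It takes functions on $eV^{(j)}$ to functions on $eV$.

Let $\Gamma$ be a free abelian, discrete and cocompact subgroup of the norm one torus of $E\otimes\KK$, supported at the non-inert $j$. We shall use two finiteness properties.
\begin{enumerate}
\item[(a)] The lattices $\Lambda\subseteq V$ that are stable under $e,f$ and satisfy $\varpi\Lambda\subseteq\Lambda^\vee\subseteq\Lambda$ form finitely many $\Gamma$-orbits. Indeed, by the Jordan--Zassenhaus theorem the stable lattices form finitely many orbits under $(E\otimes\KK)^\times$. Within an orbit, the condition on $x\Lambda$ confines $x\bar x$ to a compact subset of $\KK^\times$.
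\item[(b)] If $\varphi$ is a Schwartz function on $eV$, then $\sum_{g\in\Gamma}|\varphi(gu)|$ is locally integrable. Indeed, for a lattice $\Lambda$ the volume of $\Lambda\cap g\Lambda$ decays exponentially in $g$. The same holds if $\varphi$ is only locally integrable in the inert variables.
\end{enumerate}

\subsection{Study of $\RZ^e\cap\RZ^f$}
Put $Z=\RZ^e\cap\RZ^f$. For a point $z$ of $Z$, we write $m_z$ for the function on $e\VV$ attached to its image in $\RZ_a$.

\begin{lem}\label{lem:adic}
The formal scheme $Z$ is $\varpi$-adic. After $\Gamma$ is replaced by a subgroup of finite index, the quotient $Z/\Gamma$ is a noetherian formal scheme and $Z\to Z/\Gamma$ is a local isomorphism.
\end{lem}
\begin{proof}
If $Z$ is not $\varpi$-adic, there is a morphism $\Spf k[[y]]\to Z$ that does not factor through $Z^\red$. Let $X$ be the corresponding group over $k[[y]]$. Decompose the isocrystals of $eX$ and $(1-e)X$ under $E\otimes\KK$. On each nonzero summand acts a field whose degree is the rank. So each summand is isoclinic at both geometric points. Its slope is determined by its determinant, so it is constant. Thus $X$ is supersingular. By \cite[\S3]{OZ} it is isogenous to a constant group. By rigidity the framing is then defined over $\Spec k[[y]]$. So the morphism factors through $Z^\red$, a contradiction.

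For $(x_1,x_2)\in Z(k)$, the lattice $\Lambda(x_1)\oplus\Lambda(x_2)$ is stable under $e,f$ by \eqref{eq:vertex}. By (a), $Z$ is covered by the translates of a quasi-compact open $Z_0$. Only finitely many lattices arise from points of $Z_0$, and their stabilizers in $\Gamma$ are trivial. So $Z_0$ meets only finitely many of its translates. After shrinking $\Gamma$ it meets no nontrivial translate, and the second claim follows.
\end{proof}

\begin{lem}\label{lem:generic}
The generic fibers of $\RZ^e$ and $\RZ^f$ meet transversally. The geometric points of their intersection correspond bijectively to triples $(j,\tau,T)$. Here $j$ is inert, $\tau:K_j'\to\Cp$ extends $\phi_0$, and $T\subseteq V^{(j)}$ is a self-dual lattice stable under $e,f$. The image of this point in $\RZ_a$ is a CM point for $K_j$ with Tate module $eT$.
\end{lem}
\begin{proof}
At such a point $X$, the space $\Lie_0X\otimes\Cp$ is a two-dimensional quotient module of $\VV\otimes_E\Cp$ on which $e$ has rank one. So it is one of the simple two-dimensional summands, say the one given by $\tau:K'_j\to\Cp$. The tangent space of $Z$ there consists of the maps $\Fil_0X\otimes\Cp\to\Lie_0X\otimes\Cp$ commuting with $e,f$. It vanishes, because $c$ has no eigenvalue common to the two sides. The dimensions are complementary, so the intersection is transversal.

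The algebra $E\otimes\KK$ acts on $eX$ up to isogeny. Suppose $j$ is not inert. Then the two idempotents of $K'_j$ cut out factors exchanged by the polarization, and these have the same signature. But exactly one of them has $\Lie_0\ne0$. So $j$ is inert and $eX$ is a CM point.

Conversely, fix an inert $j$ and an embedding $\tau$ that gives a two-dimensional summand. They determine a filtered isocrystal. Away from $j$ it is that of a power of $\bar Y$. Its $j$-th component is a sum of two pieces, each of rank one over $K_j'$. Each piece has total degree zero, and its Harder--Narasimhan filtration is $K_j'$-stable and hence trivial. So the filtered isocrystal is weakly admissible. By \cite{Br} it comes from a $p$-divisible group $X$ over some $R$, unique up to isogeny. The maps $e,f$, the action of $E$ and the polarization lift up to isogeny. The parity argument in \S\ref{sec:CM} shows that $V(X)\cong V^{(j)}$, compatibly with the identification of the other components with those of $\VV$. By Tate's full faithfulness theorem, the points of $Z$ with this period correspond to the self-dual lattices in $V(X)$ that are stable under $e,f$.

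Finally, if $j$ comes from a one-dimensional summand, then $V^{(j)}$ is non-split and there is no $T$.
\end{proof}

\begin{prop}\label{prop:geom}
The function $\Int$ is locally constant on regular vectors and locally integrable on $e\VV$, and
$$\Int+\wh{\Int}=\sum_{j\ \mathrm{inert}}d_j\,P^{(j)}\SD^{(j)} .$$
\end{prop}
\begin{proof}
The sheaves $\Tor_i(\oo_{\RZ^e},\oo_{\RZ^f})$ descend to $Z/\Gamma$. Let $\zeta\in G_0(Z/\Gamma)$ be their alternating sum. By Lemmas \ref{lem:adic} and \ref{lem:generic}, the generic fiber of $Z/\Gamma$ consists of finitely many reduced points $y$, with rings of integers $R_y$, and the higher Tor sheaves are killed by a power of $\varpi$. So
$$\zeta=\sum_y[R_y]+\beta,\qquad\beta\in G_0((Z/\Gamma)^\red).$$
Away from the finitely many reductions of the points $y$, the formal scheme $Z/\Gamma$ is a scheme. There Lemma \ref{lem:cone} applies, in the quotient by $\Gamma$ of the completion of $\RZ$ along $Z$. It shows that the restriction of $\beta$ lies in $F_1$. By the localization sequence, $\beta$ itself is a combination of classes of curves and points.

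Let $u$ be regular. For a coherent sheaf $\mathcal G$ on $Z/\Gamma$, pull it back to $Z$ and take the Euler characteristic of the complex $\mathcal G(-\ZZ^e(u))\to\mathcal G$. This is finite by \eqref{eq:proper} and additive in $\mathcal G$. It vanishes on closed points, and its value on $\zeta$ is $\Int(u)$. We obtain
\begin{equation}\label{eq:decomp}
\Int(u)=\sum_{z}m_z(u)+\sum_Cn_C\deg\oo(\ZZ^e(u))|_C .
\end{equation}
Here $z$ runs over the geometric points in Lemma \ref{lem:generic}. The $C$ run over finitely many $\Gamma$-orbits of projective curves, and the integers $n_C$ are constant on orbits. By \eqref{eq:proper}, only finitely many terms contribute near a regular $u$. Each is locally constant there, by Theorems \ref{thm:B} and \ref{thm:vertical}.

By (a) and (b), both sums converge absolutely in $L^1_{\mathrm{loc}}$. So we may take the Fourier transform term by term. After pushing $C$ forward to $\RZ_a$, Theorem \ref{thm:vertical} shows that the second sum contributes nothing to $\Int+\wh\Int$. By Corollary \ref{cor:horizontal}, the point $(j,\tau,T)$ contributes $\val(\pi_j)P^{(j)}\one_{eT}$, where $\pi_j$ is a uniformizer of $K_j$. There are $[K_j:F]$ choices of $\tau$, and $[K_j:F]\val(\pi_j)=d_j$. Finally, $\sum_T\one_{eT}=\SD^{(j)}$.
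\end{proof}

\subsection{Study of the orbital integral}
We begin with a single field $K$ as in \S\ref{sec:lines}. Put $\eta(x)=(-1)^{\val_Kx}$ if $K'$ is a field, and $\eta=1$ otherwise. For a Schwartz function $\varphi$ on $K^2$ put
$$\wh\varphi(x,y)=\int\varphi(x',y')\,\psi_K(xy'+x'y)\,dx'dy',\qquad\psi_K=\psi\circ\tr_{K/F}(\delta^{-1}\,\cdot\,).$$
For $\xi\in K^\times$, and with $\vol\oo_K^\times=1$ for $d^\times x$, define
\begin{equation}\label{eq:ID}
I_\varphi(\xi)=\int_{K^\times}\varphi(x,\xi/x)\eta(x)\,d^\times x,\qquad
D_\varphi(\xi)=\int_{K^\times}\varphi(x,\xi/x)\eta(x)\big(\tfrac12\val_K\xi-\val_Kx\big)\,d^\times x .
\end{equation}
Composing with $u\mapsto(u,u)_K$ gives functions $I^U_\varphi$ and $D^U_\varphi$ on a Hermitian line $U$. For any Hermitian space we put $\gamma=1$ if it is split, and $\gamma=-1$ otherwise.

\begin{lem}\label{lem:rankone}
These functions are locally integrable, and
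$$\wh{I^U_\varphi}=\gamma_U\,I^U_{\wh\varphi},\qquad \wh{D^U_\varphi}=\gamma_U\,D^U_{\wh\varphi}+P\big(\wh{I^{U^*}_\varphi}\big).$$
Here $U^*$ is the other line if $K'$ is a field. Otherwise the last term is omitted.
\end{lem}
\begin{proof}
Averaging $\varphi$ over $(x,y)\mapsto(\lambda x,\lambda^{-1}y)$, for $\lambda\in\oo_K^\times$, commutes with the Fourier transform and does not change \eqref{eq:ID}. So it suffices to treat the functions
$$\text{(i)}\ \ \one_{\pi^\alpha\oo_K}(x)\one_{\pi^\beta\oo_K}(y),\qquad\text{(ii)}\ \ \theta(xy)\one_{\pi^\alpha\oo_K^\times}(x)\one_{\pi^\beta\oo_K^\times}(y).$$
Here $\theta$ is a character of conductor exponent $m\ge1$ with $\theta(\pi)=1$. Put $l=\alpha+\beta$. In case (i), $\wh\varphi$ is $q_K^{-l}$ times the function with parameters $(-\beta,-\alpha)$. In case (ii), it is $q_K^{-l}\mathfrak g^2$ times the function with parameters $(\theta^{-1},-\beta-m,-\alpha-m)$, where $\mathfrak g=\int_{\oo_K^\times}\theta(x)\psi_K(\pi^{-m}x)\,dx$. In both cases $\beta-\alpha$ is unchanged.

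Suppose $K'$ is not a field. Then $U=K^2$ and $I^U_\varphi=\int\varphi(\lambda x,\lambda^{-1}y)\,d^\times\lambda$. This converges in $L^1_{\mathrm{loc}}$ and commutes with the Fourier transform, which gives the first identity. In both cases (i) and (ii) we have $D_\varphi=\frac{\beta-\alpha}2I_\varphi$, which gives the second.

Suppose $K'$ is a field. In case (ii), $I_\varphi=(-1)^\alpha\theta\cdot\one_{\pi^l\oo_K^\times}$. The first identity then says that the Gauss sum of $\theta\circ\mathrm{Nm}_{K'/K}$ equals $(-1)^m\mathfrak g^2$. This is the Davenport--Hasse relation, that is, the inductivity of local constants for $K'/K$. Again $D_\varphi=\frac{\beta-\alpha}2I_\varphi$. The term with $P$ vanishes, because $\theta\circ\mathrm{Nm}_{K'/K}$ is nontrivial on units. So the second identity holds.

In case (i), let $U_0$ be the line with the parity of $l$ and let $U_1$ be the other line. Then $\gamma_{U_0}=(-1)^l=-\gamma_{U_1}$. Summing over $\alpha\le\val_Kx\le\val_K\xi-\beta$ gives
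$$I^{U_0}_\varphi=(-1)^\alpha\one_{U_0(l)},\qquad D^{U_0}_\varphi=\tfrac{\beta-\alpha}2I^{U_0}_\varphi,\qquad I^{U_1}_\varphi=0,\qquad D^{U_1}_\varphi=(-1)^\alpha\sum_{i>l}\one_{U_1(i)} .$$
Here and below $i$ runs over integers with the parity of $U_1$. The first identity on both lines, and the second on $U_0$, follow at once. On $U_1$ we find
$$\wh{D^{U_1}_\varphi}-\gamma_{U_1}D^{U_1}_{\wh\varphi}=(-1)^\alpha\Big(\sum_{i<-l}q_K^{\,i}\one_{U_1(i)}+q_K^{-l}\sum_{i>-l}\one_{U_1(i)}\Big).$$
Grouping the terms $i-1$ and $i$ in \eqref{eq:P} gives $P\one_{U_0(-l)}=\sum_iq_K^{\min(i+l,0)}\one_{U_1(i)}$. Since $\wh{I^{U_0}_\varphi}=(-1)^\alpha q_K^{-l}\one_{U_0(-l)}$, the second identity holds on $U_1$ too.
\end{proof}

\begin{prop}\label{prop:an}
The functions $\Orb$ and $\partial\!\Orb$ are locally constant on regular vectors and locally integrable on $eV$. Moreover:
\begin{enumerate}
\item We have $\wh{\Orb}=\gamma_{eV}\Orb$.
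\item If $eV$ is non-split and $\Orb=0$, then
$$\partial\!\Orb+\wh{\partial\!\Orb}=\sum_{j\ \mathrm{inert}}d_j\,P^{(j)}\Orb^{(j)} .$$
\end{enumerate}
\end{prop}
\begin{proof}
For $x\in\KK^\times$ put $v(x)=\sum_jd_j\val_{K_j}(x_j)$. For a Schwartz function $\varphi$ on $\KK^2$, define $I_\varphi$ and $D_\varphi$ by \eqref{eq:ID}, with $v$ in place of $\val_K$ and $\eta=(-1)^v=\prod_j\eta_j$. We view them as functions on $eV$ via $\xi(u)$, and we write $I_\varphi^{(j)}$ for the function on $eV^{(j)}$. For $\varphi=\bigotimes\varphi_j$ we have $D_\varphi=\sum_jd_jD_{\varphi_j}\prod_{i\ne j}I_{\varphi_i}$. Lemma \ref{lem:rankone} therefore gives, for all $\varphi$,
\begin{equation}\label{eq:product}
\wh{I_\varphi}=\gamma_{eV}I_{\wh\varphi},\qquad\wh{D_\varphi}=\gamma_{eV}D_{\wh\varphi}-\gamma_{eV}\sum_{j\ \mathrm{inert}}d_j\,P^{(j)}I^{(j)}_{\wh\varphi}.
\end{equation}

The group $(E\otimes\KK)^\times$ commutes with $e,f$ and acts simply transitively on regular vectors. So the data $(V_F,e,f,u)$, without the bilinear form, are independent of $u$. They are also the same for $V$ and $V^{(j)}$. Identify $eV_F$ with $\KK$ by means of $u$. Then the linear form $(\cdot,u)$ kills $(1-e)V_F$, and on $\KK$ it is $x\mapsto\tr_{\KK/F}(\delta^{-1}x\xi)$ with $\xi=\xi(u)$.

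We may assume that $V_F$ contains a lattice $L'$ stable under $e,f$, since otherwise all our functions vanish. Then $L$ is a lattice. Let $\ell(L')\in\mathbb Z$ be the relative length of $\varepsilon L'$ over $\varepsilon L$. Let $\varphi_{L'}$ be the characteristic function of $eL'\times(eL')^*\subseteq\KK^2$, where $*$ denotes the dual for the above trace form. Then $\wh\varphi_{L'}=\varphi_{L'}$. For $x\in\KK^\times$, the lattice $x^{-1}L'$ occurs in \eqref{eq:orb} exactly when $\varphi_{L'}(x,\xi/x)=1$. Since $\varepsilon V_F$ is free of rank one over $\KK$, we have $\ell(x^{-1}L')=\ell(L')+v(x)$.

Let $L'$ run over representatives of the finitely many $\KK^\times$-orbits of stable lattices, and put
$$\varphi=\sum_{L'}\frac{(-1)^{\ell(L')}}{\vol\operatorname{Stab}(L')}\,\varphi_{L'},\qquad\varphi'=\sum_{L'}\frac{(-1)^{\ell(L')}\ell(L')}{\vol\operatorname{Stab}(L')}\,\varphi_{L'} .$$
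Both are invariant under the Fourier transform. Unfolding \eqref{eq:orb} gives
$$\Orb=I_\varphi,\qquad\Orb^{(j)}=I^{(j)}_\varphi,\qquad\partial\!\Orb=D_\varphi-I_{\varphi'}-\tfrac12v(\xi)\,I_\varphi .$$
This proves the regularity statements, and (1) follows from \eqref{eq:product}. In case (2) the last term vanishes and $\gamma_{eV}=-1$, so (2) follows from \eqref{eq:product} as well.
\end{proof}

\subsection{Comparison of the two sides}

\begin{thm}\label{thm:FL}
For every regular semisimple triple in a Hermitian space, $\Orb(e,f,u;0)=\SD(e,f,u)$.
\end{thm}
\begin{proof}
We use induction on $n$. For $n=1$, both sides are $1$ if $\val(u,u)$ is even and non-negative, and $0$ otherwise. Let $n\ge2$. By Lemma \ref{lem:constancy} we may assume that $(e,f)$ is generic.

We have $\SD=\sum_T\one_{eT}$, where $T$ runs over the self-dual lattices stable under $e,f$. The sum converges in $L^1_{\mathrm{loc}}$ by (a) and (b) of \S\ref{sec:generic}. Each $eT$ is self-dual in $eV$, and the sum is empty if $eV$ is non-split. So $\wh\SD=\gamma_{eV}\SD$. By Proposition \ref{prop:an}(1), the difference $\Orb-\SD$ is an eigenfunction of the Fourier transform. By Proposition \ref{prop:cancel} and induction, it vanishes at all regular $u$ with $(u,u)\notin\varpi\oo_F$. By Lemma \ref{lem:uncertainty} it vanishes almost everywhere. It is locally constant on regular vectors, so it vanishes on all of them.
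\end{proof}

\begin{thm}\label{thm:A}
Let $(e,f,u)$ be regular semisimple in $\VV$, with $e\VV$ and $f\VV$ non-split. Then $\Orb(e,f,u;0)=0$ and $\partial\!\Orb(e,f,u)=\Int(e,f,u)$.
\end{thm}
\begin{proof}
Since $e\VV$ has no self-dual lattice, the first claim follows from Theorem \ref{thm:FL}. We prove the second by induction on $n\geq2$. By Lemma \ref{lem:constancy} we may assume that $(e,f)$ is generic. Put $\Delta=\Int-\partial\!\Orb$, a function on $e\VV$. Propositions \ref{prop:geom} and \ref{prop:an}(2) give
$$\Delta+\wh\Delta=\sum_{j\ \mathrm{inert}}d_j\,P^{(j)}\big(\SD^{(j)}-\Orb^{(j)}\big).$$
The right-hand side is zero, by Theorem \ref{thm:FL} applied to the spaces $V^{(j)}$.

Let $u$ be regular with $(u,u)\notin\varpi\oo_F$. If $n=2$, then $e\VV$ is a non-split line, so $(u,u)$ is not integral and both sides vanish. If $n\ge3$, then $\Delta(u)=0$ by Proposition \ref{prop:cancel} and induction. By Lemma \ref{lem:uncertainty}, $\Delta$ vanishes almost everywhere. It is locally constant on regular vectors, so $\Delta(u)=0$ for every regular $u$.
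\end{proof}

\end{document}
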